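# The cut bound for multiparty equality is tight in every network, already for polylogarithmic inputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each vertex of a connected $n$-vertex graph holds a $k$-bit string, and the vertices must decide deterministically whether all strings are equal. We show that the optimal cost in the local broadcast model is $\tau k+O(\sqrt k)$ for every fixed graph, where $\tau$ is the fractional cut lower bound. This answers a question of Esperet and Raymond. The same holds in the point-to-point model, which answers the questions of Alon, Efremenko and Sudakov. We also prove a bound that is uniform over all networks: cost $(1+\varepsilon)\tau k$ is achievable once $k\ge C\varepsilon^{-7}\log^4(n/\varepsilon)$. In general the error term cannot be bounded, and inputs of length $\Omega(\log n)$ are necessary.

## 1. Introduction

### The model

A *network* is a connected hypergraph $H=(V,E)$ on $n\ge2$ vertices. Its hyperedges, which may be repeated, are called *channels*. Each channel $e$ has a cost $w_e\ge0$ per bit and at least one member who may write on it. All members of $e$ hear what is written on $e$.

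Each vertex receives a $k$-bit input. Protocols are deterministic and static: the order, speaker and channel of the transmitted bits are fixed in advance. All vertices must accept if the inputs are equal, and some vertex must reject otherwise. Let $\mathrm{OPT}(H,k)$ be the least cost of such a protocol.

Let $\delta(S)$ be the set of channels meeting both $S$ and $V\setminus S$. The *cut bound* is
$$
\tau(H)=\min\Big\{\sum_e w_ex_e:\ x\ge0,\ \sum_{e\in\delta(S)}x_e\ge1\ \text{ for all }\emptyset\ne S\subsetneq V\Big\}.
$$

A connected graph $G$ gives two networks with unit costs.

* **Local broadcast.** Each vertex $v$ writes on its closed neighbourhood $N[v]$. Then $\delta(S)$ corresponds to the boundary $B(S)$, the set of endpoints of edges leaving $S$, and $\tau$ is the parameter $\tau^*_{\rm bnd}(G)$ of [5]. We write $\mathrm{OPT}(G,k)$ for the optimal cost and $\mathrm{OPT}(G)=\lim_k \mathrm{OPT}(G,k)/k$.
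* **Point-to-point.** The channels are the edges of $G$. By duality, $\tau$ is the fractional cut packing number $fc(G)$. The per-bit cost is denoted $f(G)$, as in [1].

Throughout, $\log$ is the binary logarithm. Implied constants are absolute unless a subscript says otherwise.

### Previous results

The lower bound $\tau k$ is known in both models [1, 7].

For local broadcast, Khan and Vaidya [7] proved $\mathrm{OPT}(G)\le4\tau^*_{\rm bnd}(G)$. Esperet and Raymond [5] proved $\mathrm{OPT}(G)\le\frac12\mathrm{tvc}(G)$ for 2-connected $G$, where $\mathrm{tvc}$ is the minimum size of a total vertex cover. They asked whether $\mathrm{OPT}(G)=\tau^*_{\rm bnd}(G)$ always holds. As a test case they proposed 2-edge-connected cubic graphs, where their bounds are $n/4$ and $3n/8$.

For point-to-point communication, Alon, Efremenko and Sudakov [1] proved $f(G)\le\frac12c_2(G)$. Here $c_2(G)$ is the least number of edges in a 2-edge-connected spanning subgraph in which edges may be doubled. They asked whether $f=\frac12c_2$ always, whether $f=fc$ always, whether $f(G)=n/2$ characterizes Hamiltonian graphs, and what $f$ is for the Petersen graph.

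The closest result elsewhere is due to Vrana and Christandl [11]. They showed that the asymptotic subrank of a hypergraph tensor is given by the minimum cut. Their construction is monomial, and it suggests another route to the limit $\mathrm{OPT}(H,k)/k\to\tau(H)$, although we have not seen this connection recorded. It concerns a fixed hypergraph. For edge-connectivity $\lambda$, their estimate loses $(|E|-\lambda)\log(2C)$ bits, where $C$ is the size of an integer orthogonal representation for which no bound is given.

### New results

**Theorem 1.** For every network $H$,
$$\tau(H)\,k\le \mathrm{OPT}(H,k)\le\tau(H)\,k+O_H(\sqrt k).$$
In particular, $\mathrm{OPT}(G)=\tau^*_{\rm bnd}(G)$ and $f(G)=fc(G)$ for every connected graph $G$.

The next theorem removes the need to fix the network.

**Theorem 2.** There is an absolute constant $C$ such that, for every $n$-vertex network $H$ and every $0<\varepsilon\le1$,
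$$k\ge C\varepsilon^{-7}\log^4(n/\varepsilon)\quad\Longrightarrow\quad \mathrm{OPT}(H,k)\le(1+\varepsilon)\,\tau(H)\,k .$$
For local broadcast in graphs of maximum degree $\Delta$, it suffices that $k\ge C(\Delta,\varepsilon)\log^2n$.

The protocols in both theorems use a single round.

**Corollary 3.**

1. $\mathrm{OPT}(G)$ and $f(G)$ are computable in polynomial time.
2. If $G$ is $d$-regular with vertex connectivity at least $(d+1)/2$, then $\mathrm{OPT}(G)=n/(d+1)$. This covers all 2-edge-connected cubic graphs and all connected vertex-transitive graphs, including cycles and hypercubes.
3. The Petersen graph has $f=5$. Hence $f\ne\frac12c_2$ in general, and $f(G)=n/2$ does not imply that $G$ is Hamiltonian.

Neither the error term in Theorem 1 nor the growth condition in Theorem 2 can be dropped.

**Theorem 4.**

1. If $G$ is connected, $d$-regular and not complete, then $\mathrm{OPT}(G,k)-\frac{nk}{d+1}\to\infty$ as $k\to\infty$.
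2. If $k\le\log n-3$, then the cycle $C_n$ satisfies $\mathrm{OPT}(C_n,k)\ge\frac{21}{16}\,\tau^*_{\rm bnd}(C_n)\,k$.

We do not determine the exact order of the error term or the optimal power of $\log n$. We also make no claim about the time needed to compute the messages.

### Method

We encode inputs as integer matrices with a common Gram matrix, a variant of Behrend's sphere construction [2]. Each input is extended to a harmonic function on the channels, as in the rubber band embeddings of Linial, Lovász and Wigderson [8]. A channel carries the rounded value of this function and a few inner products. An energy identity then forces all the inputs to be close, and hence equal.

The main work for Theorem 2 is to make the embedding quantitatively non-degenerate at every vertex. This is done in Sections 3 and 4.

## 2. Rigid fingerprints

Consider maps $f_e:\{0,1\}^k\to\{0,1\}^{\ell_e}$, one for each channel. An assignment of inputs $(x_v)_{v\in V}$ is *consistent* if $f_e(x_u)=f_e(x_v)$ whenever $u,v\in e$. The family $(f_e)$ is *rigid* if every consistent assignment is constant.

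**Lemma 5.** A protocol writing $\ell_e$ bits on each channel $e$ exists if and only if a rigid family with these lengths exists. For a rigid family and $\emptyset\ne S\subsetneq V$, the map $x\mapsto(f_e(x))_{e\in\delta(S)}$ is injective.

*Proof.* Given a rigid family, one member $v$ of each channel $e$ writes $f_e(x_v)$. Every other member compares this with the value for its own input and rejects if they differ.

Conversely, given a protocol, let $f_e(x)$ be the string written on $e$ when all inputs equal $x$. Take a consistent assignment. By induction on time, each vertex $v$ sees exactly what it would see if all inputs were $x_v$. So all vertices accept, and the assignment is constant.

Finally, if $x$ and $y$ have the same fingerprints on $\delta(S)$, then assigning $x$ to $S$ and $y$ to $V\setminus S$ is consistent. Thus $x=y$. ∎

In particular $(\ell_e/k)_e$ is feasible for the linear program, which gives the known bound $\mathrm{OPT}(H,k)\ge\tau(H)k$.

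A hypergraph is *$\lambda$-edge-connected* if $|\delta(S)|\ge\lambda$ for all $\emptyset\ne S\subsetneq V$. Our upper bounds follow from the next statement.

**Theorem 6.** Let $H$ be a $\lambda$-edge-connected hypergraph on $n\ge2$ vertices, and let $1\le\mu\le\lambda$ be an integer. Put
$$\rho=\frac{\lambda}{\lambda-\mu+1},\qquad b=236\,\rho\,\log n\,\log(\lambda n).$$
For every $k\ge1$ there is a rigid family in which every length satisfies
$$\ell_e\le \frac k\mu+O\big(\sqrt{bk}+\mu b\big).$$

Sections 3–5 prove Theorem 6. We first fix some notation.

We may assume $|E|\le\lambda(n-1)$, by the usual sparse certificate argument (cf. [9]). For $i=1,\dots,\lambda$, let $E_i$ be a minimal subfamily of $E\setminus(E_1\cup\dots\cup E_{i-1})$ with the same connected components as that family. Then $|E_i|\le n-1$. If some channel of $\delta(S)$ lies in no $E_i$, then every $E_i$ meets $\delta(S)$. So $\bigcup_iE_i$ is $\lambda$-edge-connected, and we discard the other channels.

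Fix a vertex $r$. Add a set $R$ of $\mu$ auxiliary channels equal to $\{r\}$, called *roots*. Nothing will be transmitted on them. Let $\Gamma$ be the graph on $E\cup R$ in which two channels are adjacent if they intersect. We call its vertices *nodes* and its edges *links*. Put
$$L=\lambda n\ge2,\qquad M=4\rho\log n\ge4,\qquad\text{so that}\quad b=59M\log L .$$
The graph $\Gamma$ is connected and has at most $L$ nodes and at most $L^2/2$ links.

For a set $T$ of nodes, a *$T$-forest* is a spanning forest of $\Gamma$ with exactly one node of $T$ in each component. We identify a forest with its set of links.

## 3. One forest that nearly serves every vertex

**Proposition 7.** There is an $R$-forest $F_0$ with the following property. For every $v\in V$ there are a set $T_v$ of $\mu$ nodes, each containing $v$, and a forest $F_v$ that is both an $R$-forest and a $T_v$-forest, such that
$$|F_v\,\triangle\, F_0|\le2\mu M .$$

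We need a form of hypergraph splitting-off. A stronger version is due to Bérczi, Chandrasekaran, Király and Kulkarni [3]. For completeness we give a proof, using the deletion–contraction argument of Hind and Oellermann [6].

**Lemma 8.** Let $z$ be a vertex of a $\lambda$-edge-connected hypergraph. The hyperedges containing $z$ can be partitioned into groups so that replacing each group by its union, and then deleting $z$, leaves a $\lambda$-edge-connected hypergraph.

*Proof.* Take the vertex–hyperedge incidence graph, delete $z$, and make its neighbours pairwise adjacent. Call the remaining hypergraph vertices *terminals*. This graph is *good*, meaning that no set of fewer than $\lambda$ non-terminals separates two terminals.

We claim that if $ef$ is an edge between non-terminals of a good graph, then deleting it or contracting it gives a good graph. Suppose both operations fail.

The failure of deletion gives a partition $(A_1,X,A_2)$ of the graph with $|X|\le\lambda-1$ and no $A_1$–$A_2$ edge other than $ef$. After contraction, a small separator must contain the contracted vertex. This gives a partition $(B_1,Y,B_2)$ with $e,f\in Y$, $|Y|\le\lambda$, and no $B_1$–$B_2$ edge. Here $X$ and $Y$ contain no terminals, while each $A_i$ and each $B_i$ contains one.

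After possibly exchanging $B_1$ and $B_2$, both $A_1\cap B_1$ and $A_2\cap B_2$ therefore contain terminals. All outside neighbours of $A_i\cap B_i$ lie in
$$Z_i=(X\cap B_i)\cup(X\cap Y)\cup(A_i\cap Y).$$
So each $Z_i$ separates two terminals. But $|Z_1|+|Z_2|=|X|+|Y|\le2\lambda-1$, a contradiction.

Apply the claim until no two non-terminals are adjacent. The result is the incidence graph of the required hypergraph. ∎

*Proof of Proposition 7.*

**Step 1: a short hierarchy.** A *bundle* is a subset of $E$ that is connected in $\Gamma$. It *touches* a vertex if one of its channels contains that vertex. We construct sets
$$V=U_0\supset U_1\supset\dots\supset U_J=\{r\},\qquad J\le M,$$
and successively coarser partitions $\mathcal P_0,\dots,\mathcal P_J$ of $E$ into bundles, with two properties.

* **(a)** The hypergraph on $U_i$ that has one hyperedge for each bundle of $\mathcal P_i$, consisting of the vertices of $U_i$ it touches, is $\lambda$-edge-connected.
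* **(b)** For each $u\in U_i\setminus U_{i+1}$, at least $\mu$ bundles of $\mathcal P_i$ touch both $u$ and some vertex of $U_{i+1}$.

Let $\mathcal P_0$ consist of singletons. Suppose that (a) holds for $i$ and that $|U_i|\ge2$. For each $u\in U_i\setminus\{r\}$, choose $\lambda$ bundles touching both $u$ and $U_i\setminus\{u\}$. For each of these bundles choose a vertex of $U_i\setminus\{u\}$ that it touches. This gives $\lambda$ *partners* of $u$, counted with multiplicity.

Mark each vertex of $U_i\setminus\{r\}$ independently with probability $1/(2\rho)$. Call $u$ *removable* if it is marked and at least $\mu$ of its partners are unmarked. The expected number of marked partners is at most $(\lambda-\mu+1)/2$. By Markov's inequality and independence, $u$ is removable with probability at least $1/(4\rho)$.

Fix a marking with at least $(|U_i|-1)/(4\rho)$ removable vertices. Delete these vertices one at a time using Lemma 8, merging bundles accordingly. This gives $U_{i+1}$ and $\mathcal P_{i+1}$. Merged bundles touch a common vertex, so their union is a bundle. Property (a) is preserved, and (b) holds because unmarked vertices survive. Since $|U_i|-1\le(n-1)e^{-i/(4\rho)}$, the process ends with $J\le\lceil4\rho\ln n\rceil\le M$.

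The partitions are nested, so there is a forest on $E$ in which every bundle of every $\mathcal P_i$ is connected. Extend it to an $R$-forest $F_0$.

**Step 2: cheap disjoint paths.** Fix $v\in V$, and let $E_v$ be the set of nodes containing $v$. Give the links of $F_0$ price $0$ and all other links price $1$. We show that there are $\mu$ node-disjoint paths from $R$ to $E_v$ of total price at most $\mu J$.

Deleting fewer than $\mu$ nodes leaves a root and leaves $H$ connected. So $\mu$ disjoint paths exist by Menger's theorem. Finding the cheapest such paths is a minimum-cost flow problem with unit node capacities, which has an integral optimum. By duality, the minimum price equals
$$\mu\theta-\sum_e(\beta_e-\alpha_e)\tag{1}$$
for some real numbers $\theta$ and $\alpha_e\le\beta_e$ satisfying
$$\alpha_e\le0\ \ (e\in R),\qquad \theta\le\beta_e\ \ (e\in E_v),\qquad \alpha_f\le\beta_e+\mathrm{price}(ef)\ \ (e,f\text{ adjacent}).$$
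To obtain this form, split each node into an arc of capacity one. The source has potential $0$, the sink has potential $\theta$, the entrance of $e$ has potential $\alpha_e$, and $\beta_e-\alpha_e$ is the multiplier of the capacity of $e$.

Put
$$I_e=[\alpha_e,\beta_e],\qquad \pi(u)=\min_{e\ni u}\beta_e,\qquad s_i=\max_{u\in U_i}\pi(u),$$
where the minimum is over all nodes containing $u$. Then $s_0\ge\dots\ge s_J=\pi(r)$ and $s_0\ge\theta$. The nodes containing $u$ are pairwise adjacent, so
$$\alpha_e\le\pi(u)+1\quad\text{and}\quad\beta_e\ge\pi(u)\qquad\text{whenever }u\in e.\tag{2}$$
If $ef\in F_0$, then $I_e$ and $I_f$ intersect. Hence, for each bundle $Q\in\mathcal P_i$, the set $I_Q=\bigcup_{e\in Q}I_e$ is an interval.

Suppose $s_i>s_{i+1}+1$. A vertex $u\in U_i$ with $\pi(u)=s_i$ then lies outside $U_{i+1}$. By (b) and (2), there are $\mu$ disjoint bundles $Q$ with $I_Q\supseteq(s_{i+1}+1,s_i)$. So each point of this open interval lies in at least $\mu$ of the intervals $I_e$. Each point of $(0,s_J)$ also does, because it lies in $I_e$ for every $e\in R$.

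These open intervals, some possibly empty, are pairwise disjoint. Their total length is at least $s_0-J\ge\theta-J$. Therefore $\sum_e(\beta_e-\alpha_e)\ge\mu(\theta-J)$, and (1) is at most $\mu J$.

**Step 3: completing the paths.** Let $T_v\subseteq E_v$ be the set of last nodes of the $\mu$ paths. Each path contains exactly one root. When the roots are identified to a single node, the paths form an acyclic graph and $F_0$ becomes a spanning tree. So the paths extend to an $R$-forest $F_v$ using only additional links of $F_0$.

Each component of $F_v$ contains exactly one of the paths, so $F_v$ is also a $T_v$-forest. Finally, $|F_v|=|F_0|$ and $|F_v\setminus F_0|\le\mu M$. ∎

## 4. A well-conditioned harmonic embedding

Give each link $a$ a conductance $c_a>0$. Assign to the roots the standard basis row vectors of $\mathbb R^\mu$. This assignment has a unique extension $e\mapsto p_e\in\mathbb R^\mu$ to all nodes such that
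$$\sum_{f\text{ adjacent to }e}c_{ef}(p_e-p_f)=0\qquad(e\notin R).\tag{3}$$
By the maximum principle, each $p_e$ is a probability vector. Let $P_v$ be the $\mu\times\mu$ matrix with rows $p_e$, $e\in T_v$.

**Proposition 9.** The conductances can be chosen so that $c_a\le L^{26}$ for all links, $c_a\ge1$ for $a\in F_0$, and
$$|\det P_v|\ge L^{-54\mu M}\qquad\text{for all }v\in V.$$

The determinant is a signed sum over forests. To control cancellation we use an anti-concentration inequality that depends neither on the degree nor on the number of variables.

**Lemma 10.** Let $\xi_1,\xi_2,\dots$ be independent, each with density $\frac18y^{-9/8}$ on $[1,\infty)$. If a real multilinear polynomial $\Phi$ has a coefficient $\gamma\neq0$, then
$$\mathbb E\,|\Phi(\xi)|^{-1/2}\le|\gamma|^{-1/2}.$$

*Proof.* It suffices to prove, for one variable $\xi$ and with the convention $0^{-1/2}=\infty$, that
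$$\mathbb E\,|a_0+a_1\xi|^{-1/2}\le\min\{|a_0|^{-1/2},|a_1|^{-1/2}\}.\tag{4}$$
Indeed, write $\Phi=\Phi_0+\xi_1\Phi_1$, condition on the other variables, and apply induction to a polynomial $\Phi_i$ that has the coefficient $\gamma$.

The density is at most $1/8$. So for every real $x$,
$$\mathbb E\,|\xi-x|^{-1/2}=\int_0^\infty\Pr\big(|\xi-x|\le y^{-2}\big)\,dy\le\int_0^\infty\min\Big\{1,\frac1{4y^2}\Big\}dy=1 .$$
This gives the second bound in (4).

For the first bound we must show $\mathbb E|1-\beta\xi|^{-1/2}\le1$ for all real $\beta$. This is clear unless $0<\beta<2$. In that case
$$\mathbb E\,|1-\beta\xi|^{-1/2}-1=\frac{\beta^{1/8}}8\int_\beta^\infty\big(|1-s|^{-1/2}-1\big)s^{-9/8}\,ds .$$
The integrand is positive on $(0,2)$, so extending the range to $(0,\infty)$ only increases the integral. On $(0,1)$ we have $(1-s)^{-1/2}-1\le s(1-s)^{-1/2}$. The integral is therefore at most
$$\int_0^1\frac{ds}{\sqrt{s(1-s)}}+\int_1^\infty\frac{ds}{s\sqrt{s-1}}-\int_1^\infty s^{-9/8}ds=2\pi-8<0.\qquad∎$$

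*Proof of Proposition 9.* Let $K$ be the weighted Laplacian of $\Gamma$, and let a bar denote the complement of a set of nodes. Define two square matrices:

* $A$ consists of the rows of $K$ indexed by $\bar R$, followed by the unit rows indexed by $T_v$.
* $W$ consists of the unit columns indexed by $\bar R$, followed by the $\mu$ coordinate functions of $p$.

Then $\det W=\pm1$ and $\det A=\pm\det K_{\bar R,\bar T_v}$. By (3),
$$AW=\begin{pmatrix}K_{\bar R,\bar R}&0\\ *&P_v\end{pmatrix},\qquad\text{so}\qquad|\det P_v|=\frac{|\det K_{\bar R,\bar T_v}|}{\det K_{\bar R,\bar R}}.$$

Write $K=B^{\mathsf T}\mathrm{diag}(c)B$, where $B$ is a signed link–node incidence matrix. A square minor $\det B_{F,\bar T}$ equals $\pm1$ if $F$ is a $T$-forest, and $0$ otherwise. With $c^F=\prod_{a\in F}c_a$, the Cauchy–Binet formula gives
$$|\det P_v|=\frac{\big|\sum_{F\text{ an }R\text{-forest and a }T_v\text{-forest}}\pm c^F\big|}{\sum_{F\text{ an }R\text{-forest}}c^F},\tag{5}$$
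where the signs do not depend on $c$.

Let $t_a=L^{-26}\xi_a$, with the $\xi_a$ as in Lemma 10. Set $c_a=1/t_a$ for $a\in F_0$ and $c_a=t_a$ otherwise. Dividing both sums in (5) by $c^{F_0}$ turns $c^F$ into $\prod_{a\in F\triangle F_0}t_a$. Distinct forests give distinct monomials. Write the resulting fraction as $|\Phi_v|/Z$.

Each $t_a$ exceeds $L^{-2}$ with probability $L^{-3}$. So with probability at least $1-1/(2L)\ge3/4$, every $t_a$ lies in $[L^{-26},L^{-2}]$. In this event the conductances satisfy the required bounds, and
$$Z\le\prod_a(1+t_a)\le e^{1/2}<2 .$$

The polynomial $\Phi_v$ is multilinear in $\xi$. By Proposition 7, the coefficient coming from $F_v$ has absolute value at least $L^{-52\mu M}$. Lemma 10 and Markov's inequality give
$$\Pr\Big(|\Phi_v|<\frac{L^{-52\mu M}}{4n^2}\Big)\le\frac1{2n}.$$
So with probability at least $1/4$ the earlier event holds and, for all $v$,
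$$|\det P_v|\ge\frac{L^{-52\mu M}}{8n^2}\ge L^{-52\mu M-5}\ge L^{-54\mu M}.\qquad∎$$

## 5. The fingerprints

Fix conductances as in Proposition 9. Let $q$ and $D$ be positive integers, to be chosen later. For a matrix $X\in\{0,\dots,q-1\}^{\mu\times D}$ and a node $e$, define
$$h_e(X)=\lfloor p_eX\rfloor,\qquad f_e(X)=\big(h_e(X),\ h_e(X)X^{\mathsf T}\big),$$
where the floor is taken entrywise. The first component of $f_e(X)$ consists of $D$ integers in $[0,q)$. The second consists of $\mu$ integers in $[0,Dq^2)$. All norms below are Euclidean.

**Lemma 11.** Suppose the matrices $(X_v)_{v\in V}$ all have the same Gram matrix $X_vX_v^{\mathsf T}$, and $f_e(X_u)=f_e(X_v)$ whenever $u,v\in e\in E$. Then, for every node $e$ and every $v\in e$,
$$\|p_e(X_v-X_r)\|\le L^{15}\sqrt D .$$

*Proof.* For a node $e$, choose any $u\in e$ and put
$$h_e=h_e(X_u),\qquad z_e=h_e(X_u-X_r)^{\mathsf T},\qquad g_e=h_e-p_eX_r .$$
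By hypothesis, these do not depend on the choice of $u$. For a root $e$ we have $z_e=0$. We also have $g_e=0$, because $p_eX_r$ is a row of $X_r$.

Orient each link $a=ef$ arbitrarily. Write $\nabla_ah=h_e-h_f$, and similarly for $p$, $z$ and $g$. Choose $u\in e\cap f$. The Gram matrices agree, so $\|(\nabla_ap)X_u\|=\|(\nabla_ap)X_r\|$. Expanding the squares gives
$$\|\nabla_ag\|^2-\|\nabla_ah-(\nabla_ap)X_u\|^2=2\big\langle\nabla_ah,(\nabla_ap)(X_u-X_r)\big\rangle=2\langle\nabla_az,\nabla_ap\rangle .$$
Each entry of $\nabla_ah-(\nabla_ap)X_u$ is a difference of two fractional parts. Hence
$$\|\nabla_ag\|^2\le D+2\langle\nabla_az,\nabla_ap\rangle .$$

Multiply by $c_a$ and sum over all links. The last terms cancel:
$$\sum_ac_a\langle\nabla_az,\nabla_ap\rangle=\sum_e\Big\langle z_e,\sum_{f\text{ adjacent to }e}c_{ef}(p_e-p_f)\Big\rangle=0,$$
since $z$ vanishes on $R$ and (3) holds elsewhere. Therefore
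$$\sum_ac_a\|\nabla_ag\|^2\le D\sum_ac_a\le L^{28}D.$$

For $a\in F_0$ we have $c_a\ge1$, so $\|\nabla_ag\|\le L^{14}\sqrt D$. Following $F_0$ from $e$ to a root gives $\|g_e\|\le(L-1)L^{14}\sqrt D$. Finally,
$$\|p_e(X_v-X_r)\|\le\|p_eX_v-h_e\|+\|g_e\|\le\sqrt D+\|g_e\|\le L^{15}\sqrt D.\qquad∎$$

*Proof of Theorem 6.* Let $\mathcal Y_v$ be the set of integer $\mu\times D$ matrices $Y$ such that every row of $P_vY$ has norm at most $L^{15}\sqrt D$. Let $\mathcal Y=\bigcup_v\mathcal Y_v$. This set is symmetric and contains $0$.

We bound its size by volume. The unit cubes $Y+[0,1)^{\mu\times D}$, for $Y\in\mathcal Y_v$, are disjoint. The rows of $P_v$ are probability vectors, so left multiplication by $P_v$ maps these cubes into a product of $\mu$ balls of radius $2L^{15}\sqrt D$. This map multiplies volumes by $|\det P_v|^D$. A ball of radius $\sqrt D$ in $\mathbb R^D$ has volume at most $(2\pi e)^{D/2}\le5^D$. Hence
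$$|\mathcal Y|\le n\,L^{54\mu MD}\,(10L^{15})^{\mu D}\le L^{(54M+20)\mu D}\le2^{b\mu D}.$$

The $q^{\mu D}$ matrices $X$ have at most $(Dq^2)^{\mu^2}$ different Gram matrices. Take a largest class with a common Gram matrix. Repeatedly select a matrix $X$ from this class and discard all of $X+\mathcal Y$. This yields a set $\mathcal C$ in which no two distinct matrices differ by an element of $\mathcal Y$. If $q=2^s$, then
$$\log|\mathcal C|\ge\mu\big((D-2\mu)s-\mu\log D-bD\big).\tag{6}$$
For a consistent assignment of matrices from $\mathcal C$, Lemma 11 gives $X_v-X_r\in\mathcal Y_v$, and hence $X_v=X_r$, for every $v$. So the fingerprints are rigid on $\mathcal C$.

Now choose
$$D=4\mu+\big\lceil\sqrt{k/b}\,\big\rceil,\qquad s=\Big\lceil\frac{k/\mu+\mu\log D+bD}{D-2\mu}\Big\rceil .$$
By (6), $|\mathcal C|\ge2^k$. So we can encode the inputs injectively in $\mathcal C$.

It remains to bound the lengths. We have
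$$\mu\log D=\mu\log\mu+\mu\log(D/\mu)\le\mu b+D\le2bD.$$
Thus $(D-2\mu)s\le k/\mu+4bD$. Since $D\ge4\mu$, this also gives $4\mu s\le8k/D+8bD$. Each fingerprint therefore has length at most
$$Ds+\mu(2s+\log D+1)\le\frac k\mu+\frac{8k}D+15bD=\frac k\mu+O\big(\sqrt{bk}+\mu b\big).\qquad∎$$

## 6. Attaining the cut bound

We apply Theorem 6 to hypergraphs made of copies of the channels of $H$. The fingerprints of all copies of $e$ are concatenated and written on $e$. Each copy of $e$ has cost $w_e$. Write $\tau=\tau(H)$, and fix a rational optimal solution $x$ of the linear program.

*Proof of Theorem 1.* Let $\lambda$ be a common denominator of the $x_e$, and take $\lambda x_e$ copies of each channel $e$. The resulting hypergraph is $\lambda$-edge-connected and has total cost $\lambda\tau$. Theorem 6 with $\mu=\lambda$ gives a protocol of cost at most
$$\lambda\tau\big(k/\lambda+O_H(\sqrt k)\big)=\tau k+O_H(\sqrt k).$$
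The lower bound follows from Lemma 5. ∎

For Theorem 2 we need $\lambda$ to be small. Estimate (7) below is the hypergraph unreliability bound of Cen, Li and Panigrahi [4]; we include a short proof.

**Lemma 12.** Let $0<\varepsilon\le1$ and $\lambda=\lceil\varepsilon^{-2}\ln(2n^2/\varepsilon)\rceil$. Some multiset of channels is $\lambda$-edge-connected and has total cost at most $(1+\varepsilon)^3\lambda\tau$.

*Proof.* Let $H_t$ contain a Poisson number of copies of each channel $e$, independently, with mean $tx_e$. We claim that
$$\Pr(H_t\text{ is disconnected})\le n^2e^{-t}.\tag{7}$$

Put $m=\sum_ex_e\ge1$. We can generate $H_t$ by making a Poisson number of independent draws, with mean $tm$, each of which selects $e$ with probability $x_e/m$.

Suppose there are currently $j\ge2$ components, and channel $e$ meets $s_e$ of them. Summing the cut constraints of the components gives $\sum_{e:s_e\ge2}x_es_e\ge j$. Drawing a channel with $s_e\ge2$ changes $\binom j2$ to
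$$\binom{j-s_e+1}2\le\binom j2\Big(1-\frac{s_e}j\Big).$$
So each draw multiplies the expectation of $\binom j2$ by at most $1-1/m$. Averaging over the number of draws bounds the final expectation by $\binom n2e^{-t}$. This proves (7).

Now take $t=(1+\varepsilon)^2\lambda$. Keep each copy in $H_t$ independently with probability $\sigma=\varepsilon/(1+\varepsilon)$. The result is distributed as $H_{\sigma t}$. If $H_t$ has a cut with fewer than $\lambda$ copies, then all of them are discarded with probability at least $(1-\sigma)^\lambda\ge e^{-\varepsilon\lambda}$. Hence
$$\Pr(H_t\text{ is not }\lambda\text{-edge-connected})\le n^2e^{-\sigma t+\varepsilon\lambda}=n^2e^{-\varepsilon^2\lambda}\le\varepsilon/2 .$$
The expected cost of $H_t$ is $t\tau$. So some $\lambda$-edge-connected outcome has cost at most $t\tau/(1-\varepsilon/2)\le(1+\varepsilon)^3\lambda\tau$. ∎

*Proof of Theorem 2.* Apply Theorem 6 to the multiset from Lemma 12, with $\mu=\lceil\lambda/(1+\varepsilon)\rceil$. Then $\rho\le2/\varepsilon$, and so
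$$\mu=O\big(\varepsilon^{-2}\log(n/\varepsilon)\big),\qquad b=O\big(\varepsilon^{-1}\log^2(n/\varepsilon)\big).$$
The hypothesis on $k$ gives $\mu^2b/k=O(\varepsilon^2/C)$. For large $C$, every fingerprint therefore has length at most $(1+\varepsilon)k/\mu$. The total cost is at most $(1+\varepsilon)^5\tau k$. Replacing $\varepsilon$ by $\varepsilon/10$ proves the first statement.

For local broadcast with maximum degree $\Delta$, summing the constraints of the singletons gives $n\le(\Delta+1)\tau$. Take $\lambda=\mu=\lceil(\Delta+1)/\varepsilon\rceil$ and $\lceil\lambda x_e\rceil$ copies of each channel. This multiset is $\lambda$-edge-connected and has cost at most $\lambda\tau+n\le(1+\varepsilon)\lambda\tau$. Now $\mu^2b=O_{\Delta,\varepsilon}(\log^2n)$, and we conclude in the same way. ∎

*Proof of Corollary 3.*

(1) Separation for the linear program is a minimum cut problem in a weighted hypergraph. It reduces to maximum flows with node capacities in the incidence graph. So the ellipsoid method computes $\tau$ in polynomial time.

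(2) Summing the constraints of the singletons gives $\tau\ge n/(d+1)$. For equality it suffices to show that $|B(S)|\ge d+1$ for every cut, since the constant weight $1/(d+1)$ is then feasible.

If $S\subseteq B(S)$, then $N[v]\subseteq B(S)$ for any $v\in S$, and we are done. The case $V\setminus S\subseteq B(S)$ is symmetric. Otherwise $B(S)\cap S$ and $B(S)\setminus S$ are disjoint vertex separators, each of size at least $(d+1)/2$.

For the examples, a 2-edge-connected cubic graph is 2-connected. A connected vertex-transitive graph of degree $d\ge2$ has connectivity at least $2(d+1)/3$ [12].

(3) The Petersen graph is 3-edge-connected and has 15 edges. Weight $1/3$ on each edge shows $fc\le5$, and the singleton cuts show $fc\ge5$. The graph is not Hamiltonian and has $c_2=11$ [1]. ∎

## 7. Proof of Theorem 4

Take an optimal local broadcast protocol. By Lemma 5 it gives a rigid family, where $f_v$ is the fingerprint of the channel $N[v]$ and takes values in $\Sigma_v=\{0,1\}^{\ell_v}$.

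**Part 1.** We use the hypergraph removal lemma of Gowers and of Nagle, Rödl, Schacht and Skokan, in the form given by Tao [10].

> Fix a uniform hypergraph $\mathcal H$ on a finite set $V$, and $\gamma>0$. There is $\eta>0$ with the following property. Let $\Sigma_v$ ($v\in V$) be non-empty finite sets, and let $A_e\subseteq\prod_{v\in e}\Sigma_v$ for $e\in\mathcal H$. Suppose at most an $\eta$ fraction of the points of $\prod_{v\in V}\Sigma_v$ project into every $A_e$. Then one can delete at most $\gamma\prod_{v\in e}|\Sigma_v|$ elements from each $A_e$ so that no such point remains.

Suppose that $\sum_v\ell_v\le nk/(d+1)+c$ for a constant $c$ and infinitely many $k$. By Lemma 5, each of the $n$ sums $\sum_{u\in N[v]}\ell_u$ is at least $k$. Their total is at most $nk+(d+1)c$. So each is at most $k+(d+1)c$.

Let $\mathcal H$ consist of the closed neighbourhoods, and put
$$A_e=\{(f_u(x))_{u\in e}:x\in\{0,1\}^k\}.$$
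A point that projects into every $A_e$ gives a consistent assignment. By rigidity, the only such points are the $2^k$ points $(f_u(x))_{u\in V}$. They form a fraction at most $2^{k-nk/(d+1)}$ of all points. This tends to $0$, since $n>d+1$.

By the removal lemma, $o(2^k)$ deletions destroy all these points. But $x\mapsto(f_u(x))_{u\in N[v]}$ is injective for every $v$, so each deletion destroys at most one of them. This is a contradiction.

**Part 2.** Call an edge $uv$ of $C_n$ *light* if $\ell_u+\ell_v<k$. On a light edge, the map $x\mapsto(f_u(x),f_v(x))$ takes at most $2^{k-1}$ values. So at least $2^{k-1}$ unordered pairs of distinct inputs collide under it.

Any two edges of the cycle form a cut whose boundary is their set of endpoints. By Lemma 5, no pair of inputs collides on two edges. Hence there are at most $\binom{2^k}2/2^{k-1}<2^k$ light edges. Summing over all edges and using $2^k\le n/8$ gives
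$$2\sum_v\ell_v\ge k(n-2^k)\ge\tfrac78\,kn .$$
Since $\tau^*_{\rm bnd}(C_n)=n/3$, the claim follows. ∎
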